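# L-BFGS Can Be Polynomially Slower Than the Gradient Method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the standard L-BFGS method does not have the worst-case rate of the gradient method on smooth strongly convex functions, so no Lyapunov function can certify that rate. For every memory size $m\ge5$ and every large condition number $\kappa$, we construct a function on which L-BFGS with exact line search needs $\Omega(\kappa^{1+\delta})$ iterations to halve the optimality gap. Here $\delta\ge1/12$ for all such $m$, and $\delta=1/8$ for half of them. It follows that L-BFGS also misses the $O(1/k)$ rate on smooth convex functions. The cause is the usual scaling of the initial matrix. If the scaling is replaced by its running minimum, a nonquadratic Lyapunov function gives the complexity $O(m\kappa\log(1/\epsilon))$ under the Wolfe conditions.

## 1 Introduction

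We consider the problem
$$\operatorname*{minimize}_{x\in\mathbb R^d}\ f(x),\tag{$\mathcal P$}$$
where $f$ is $L$-smooth and $\mu$-strongly convex, with condition number $\kappa=L/\mu$. The gradient method halves the optimality gap in $O(\kappa)$ iterations, and accelerated methods do so in $O(\sqrt\kappa)$.

Taylor, Van Scoy and Lessard (2018) automated the search for Lyapunov functions of fixed-step methods. They also began to extend it to methods that choose their coefficients by line or subspace searches. The most widely used method of that kind is L-BFGS (Nocedal, 1980; Liu and Nocedal, 1989). With exact line search it coincides with conjugate gradients on quadratics, and in practice it is usually much faster than the gradient method. One would hope to certify at least the rate of the gradient method for it.

We prove that this is impossible. The counterexample uses the textbook algorithm, starts with an empty memory, and takes exact line search steps that also satisfy the strong Wolfe conditions. We then show that a parameter-free change of one scalar restores linear dependence on $\kappa$.

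### 1.1 Organization

Section 2 defines the method, and Section 3 gives two algebraic facts about its memory. Section 4 states the results and compares them with earlier work. Section 5 proves the lower bound. Section 6 treats smooth convex functions, and Section 7 concludes. The Lyapunov bound is proved in the appendix.

### 1.2 Preliminaries

We write $\mathcal F_{\mu,L}$ for the class of $L$-smooth $\mu$-strongly convex functions, $|\cdot|$ for the Euclidean norm, and $x_\star,f_\star$ for the minimizer and the minimum. For a finite family of triples $(x_i,g_i,f_i)$, put
$$\Delta(i,k)=f_i-f_k-g_k^\top(x_i-x_k).$$
By Taylor, Hendrickx and Glineur (2017, Theorem 4), some $f\in\mathcal F_{\mu,L}$ has $f(x_i)=f_i$ and $\nabla f(x_i)=g_i$ for all $i$ if and only if, for all $i,k$,
$$2\Big(1-\frac\mu L\Big)\Delta(i,k)\ge\frac1L|g_i-g_k|^2+\mu|x_i-x_k|^2-\frac{2\mu}L(g_i-g_k)^\top(x_i-x_k).$$
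The last inner product equals $\Delta(i,k)+\Delta(k,i)$. For $\mu\le L/2$ it therefore suffices that
$$\Delta(i,k)\ge \frac1L|g_i-g_k|^2+\mu|x_i-x_k|^2\quad\text{for all }i,k.\tag{1}$$

## 2 The L-BFGS Method

Let $g_k=\nabla f(x_k)$, $s_k=x_{k+1}-x_k$ and $y_k=g_{k+1}-g_k$. Define
$$D_k=y_k^\top s_k,\qquad p_k=s_k/D_k,\qquad E_k=I-p_ky_k^\top,\qquad \Phi_k(H)=E_kHE_k^\top+D_kp_kp_k^\top .$$
The pair $(s_l,y_l)$, or simply pair $l$, is *in memory* at iteration $k$ if $k_0\le l<k$, where $k_0=\max(0,k-m)$. The method is
$$x_{k+1}=x_k-\zeta_kH_kg_k,\qquad H_k=\Phi_{k-1}\circ\dots\circ\Phi_{k_0}(\gamma_kI).\tag{$\mathcal M$}$$
The *standard scaling* is $\gamma_k=D_{k-1}/|y_{k-1}|^2$, with $\gamma_0>0$ arbitrary.

The step size $\zeta_k$ comes from a line search. The Wolfe conditions, with $0<c_1<c_2<1$, are
$$f(x_k)-f(x_{k+1})\ge-c_1g_k^\top s_k,\qquad g_{k+1}^\top s_k\ge c_2g_k^\top s_k.$$
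The strong Wolfe conditions also require $|g_{k+1}^\top s_k|\le c_2|g_k^\top s_k|$. Exact line search gives
$$p_k=-\frac{H_kg_k}{g_k^\top H_kg_k},\qquad g_k^\top p_k=-1,\qquad g_{k+1}^\top p_k=0.$$
To construct a run, we may therefore choose any $D_k>0$ and any $g_{k+1}\perp p_k$ at each iteration, provided that (1) holds in the end.

## 3 What Does the Method Remember?

Put $Z=E_{k-1}\cdots E_{k_0}$ and $z_l=E_{k-1}\cdots E_{l+1}p_l$. Expanding and telescoping give
$$H_k=\gamma_kZZ^\top+\sum_lD_lz_lz_l^\top,\qquad Z=I-\sum_lz_ly_l^\top,\tag{2}$$
with sums over the memory. At iteration $k$, we call a pair $l$ in memory *dead* if $z_l=0$, and *inert* if $g_i^\top p_l=0$ for all $l<i\le k$. A dead pair stays dead.

**Lemma 1 (Inert pairs).** *If pair $l$ is inert at iteration $k$, then $z_l=p_l$, and $y_l^\top p_i=0$ for $l<i\le k$.*

*Proof.* We have $y_i^\top p_l=0$ for $l<i<k$, so $z_l=p_l$. By induction, $y_l^\top E_i=y_l^\top$ for $l<i<k$, while $y_l^\top E_l=0$. Hence $y_l^\top Z=0$, and $y_l^\top z_i=0$ for $i\neq l$. By (2), $y_l^\top H_kg_k=D_lp_l^\top g_k=0$. ∎

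In particular, exact line search gives $y_{k-1}^\top p_k=0$.

**Lemma 2 (Reduced form).** *Consider a run with exact line search. Let $B$, $P=B+1$ and $F=B+2$ be indices, with $B$ in memory at iteration $k\ge F$. Suppose that each older pair in this memory was dead or inert at iteration $F$, and let $\mathcal A$ be the set of inert ones.*

*Write $y_B=\varepsilon_Bu$ and $h=D_B/\varepsilon_B^2$. Let $v\in\operatorname{span}(p_B,p_P)$ satisfy $u^\top v=-1$ and $y_P^\top v=0$. Then*
$$Z_0:=E_P\cdots E_{k_0}=I-\sum_{l\in\mathcal A}p_ly_l^\top+vu^\top-p_Py_P^\top\tag{3}$$
*is a projection with kernel $\mathcal U=\operatorname{span}(v,\,p_P,\,p_l:l\in\mathcal A)$. If $g=\beta u+\alpha y_P+q$ with $q\perp\mathcal U$, and $g\perp p_F,\dots,p_{k-1}$, then*
$$H_kg=E_{k-1}\cdots E_F\big(\gamma_kZ_0q-\beta hv+\alpha D_Pp_P\big),\qquad g^\top H_kg=\gamma_k|q|^2+h\beta^2+D_P\alpha^2.\tag{4}$$

*Proof.* At iteration $F$ we have $z_B=-v/\varepsilon_B$ and $z_P=p_P$. Each older $z_l$ is $p_l$ or $0$. This gives (3). By Lemma 1, the families $(p_l,-v,p_P)$ and $(y_l,u,y_P)$ are biorthogonal. So $Z_0$ is a projection with kernel $\mathcal U$, and $Z_0^\top g=q$. Finally, $E_i^\top g=g$ for $F\le i<k$, and (2) gives (4). ∎

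## 4 Main Results

### 4.1 A Lower Bound for the Standard Scaling

For $m\ge5$, define
$$j=\begin{cases}1&\text{if }m\equiv0,3\pmod 4,\\2&\text{otherwise, if }m\equiv0,3,4\pmod5,\\3&\text{in all other cases,}\end{cases}\qquad\delta=\frac1{2j+6}\in\Big\{\frac18,\frac1{10},\frac1{12}\Big\}.$$

**Theorem 1 (Main Result).** *For each $m\ge5$ there is a constant $C_m$ with the following property. Whenever $\kappa=L/\mu\ge C_m$, there are $d$, $f\in\mathcal F_{\mu,L}(\mathbb R^d)$ and $x_0$ such that $(\mathcal M)$, with the standard scaling and exact line search, satisfies*
$$f(x_k)-f_\star\ge\tfrac12\big(f(x_0)-f_\star\big)\qquad\text{for all }k\le\kappa^{1+\delta}/C_m.$$
*These steps satisfy the strong Wolfe conditions for all $c_1\le1/2$ and $c_2>0$.*

Consequently, standard L-BFGS has no Lyapunov function of any form that satisfies, on all of $\mathcal F_{\mu,L}$,
$$f(x_k)-f_\star\le\mathcal V_k,\qquad\mathcal V_0\le\operatorname{poly}(\kappa)\,(f(x_0)-f_\star),\qquad\mathcal V_{k+1}\le(1-\Omega(1/\kappa))\,\mathcal V_k.$$

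### 4.2 A Lyapunov Function for Monotone Scaling

**Theorem 2.** *Let $f\in\mathcal F_{\mu,L}$ and $m\ge1$. Run $(\mathcal M)$ with Wolfe steps and $\gamma_k=\min_{l<k}D_l/|y_l|^2$ for $k\ge1$. Since $\gamma_0$ does not affect the first direction, take $\gamma_0=\gamma_1$. Put*
$$\theta=\frac{c_1(1-c_2)}{(m+1)\kappa},\qquad U_k=2^{\min(k,m)}(L\gamma_k)^{m+1}\det(H_k/\gamma_k),\qquad\mathcal V_k=(f(x_k)-f_\star)\,U_k^\theta .$$
*Then $f(x_k)-f_\star\le\mathcal V_k$, $\ \mathcal V_0\le2(f(x_0)-f_\star)$, and $\mathcal V_{k+1}\le\exp(-\theta)\,\mathcal V_k$.*

### 4.3 Comparison to Earlier Work

**Upper bounds.** Liu and Nocedal (1989) proved that L-BFGS converges linearly. Their argument bounds the condition number of $H_k$ and yields a power of $\kappa$ that grows with $m$. For full-memory BFGS with a Wolfe line search, Jin, Jiang and Mokhtari (2024) obtained the rate $1-\Omega(1/\kappa)$, and Ding et al. (2026) treated smooth convex functions. Theorem 1 shows that the former rate does not extend to standard L-BFGS. The proof of Theorem 2 adapts the determinant argument of Powell (1976) and Byrd and Nocedal (1989), adding a bound on the effect of forgetting a pair.

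**Lower bounds.** Nemirovski and Yudin (1983) showed that classical nonlinear conjugate gradient methods do not accelerate. Das Gupta et al. (2023) used performance estimation to find short runs on which they do no better than the gradient method. Asl and Overton (2021) showed that scaling can make L-BFGS with $m=1$ fail on a nonsmooth convex function. Diao (2026) gives failures of L-BFGS on nonconvex functions. We know of no earlier published lower bound for L-BFGS on $\mathcal F_{\mu,L}$ that is superlinear in $\kappa$.

**Technique.** Prescribing a trajectory first and finding the function afterwards is the approach of Powell (1984) and Dai (2002). Goujaud, Taylor and Dieuleveut (2023) combine it with convex interpolation for the heavy-ball method.

## 5 Proof of Theorem 1

We keep the gradient close to a unit vector $e$. After a bounded number of iterations, each step decreases $f$ by only $\varepsilon^2/2$, whereas a gradient step would decrease it by a constant.

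Sustaining this requires a steady supply of very long steps, and forgetting provides them. We take a step along a new coordinate and give its $y$ a component along $e$. While this pair is in memory, Lemma 1 forces later steps to have a small component along that coordinate. After the pair is forgotten, the coordinate lies almost in the span of the remembered steps. A large $\gamma_k$ then produces a very long step along it.

### 5.1 Schedule and Parameters

**Cycles.** Cycle $t\ge1$ consists of a *retrieval* step $R_t$, then $j_t$ *passes*, then a *fresh* step $F_t$, then a step $O_t$ along an old direction. Retrievals and passes are called *travel steps*. Cycle $0$ consists of the iterations $0,1,2$, $F_0=3$ and $O_0=4$. In each cycle we write $P=F_t-1$ and $B=F_t-2$.

If $j\le2$, take $j_t=j$. If $j=3$, then $m\in\{6,17\}$ or $m\ge21$, so $m$ is a sum of fives and sixes. In that case let the cycle lengths $j_t+3$ run periodically through these summands. In all cases there is an integer $c\ge2$ with the following property.

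> **(S)** At iteration $R_t$, the pair $F_s$ is in memory exactly when $t-c<s<t$. The pair forgotten between iterations $R_t$ and $R_t+1$, if there is one, is not of type $F$ or $O$.

For $j\le2$ this holds because $m\not\equiv1,2\pmod{j+3}$. For $j=3$ it holds because the schedule has period $m$. Cycles $1\le t<c$ are *warm-up* cycles, and cycles $t\ge c$ are *regular*.

**Scales.** Fix $\eta>0$ small in terms of $m$, and then $\varepsilon>0$ small in terms of $\eta$. Constants in $O(\cdot)$ depend only on $m$. Constants in $O_\eta(\cdot)$ may also depend on $\eta$. Put
$$\ell=\eta^{-3}\varepsilon^{-j-5},\quad W=j\varepsilon\ell,\quad\Gamma=\eta^{-1}\varepsilon^{-j-2},\quad\psi=\frac6{\Gamma\ell},\quad M=\lfloor\eta/\psi^2\rfloor,\quad T=2c+1.$$
We construct the run up to iteration $N=F_M$.

**Increments.** Each of the $j_t$ travel steps $k<P$ has an increment $\varepsilon_k$.

- In warm-up cycles all increments equal $\eta$.
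- In regular cycles with $j_t=j$ they all equal $\varepsilon$.
- In regular cycles with $j_t=2<j$ they are $\varepsilon^2/3$ and $3\varepsilon-\varepsilon^2/3$, in this order.

In a regular cycle their sum is thus $j\varepsilon$ and their product is $(1+O(\varepsilon))\varepsilon^j$.

**Nominal lengths.** Set $\ell_2=1$ and $\ell_F=\ell_O=\ell$. Set $\ell_R=\Gamma\ell$ in regular cycles and $\ell_R=\eta^3\ell$ in warm-up cycles. Along the passes, set $\ell_{k+1}=\varepsilon_k\ell_k$.

**The numbers $D_k$.** For $k>F_{c-1}$, set $D_k=\varepsilon^2$. For $1\le k\le F_{c-1}$, set:

| Step | $F_t$ | $P$ | other travel steps | $O_t$ and $k=1$ |
|---|---|---|---|---|
| $D_k$ | $\varepsilon^{-j-2+t/c}$ | $\ell^2/(\eta\ell_P^2)$ | $\eta^2$ | $1$ |

The value $D_0$ will not affect any $p_k$ and is chosen last. In every cycle,
$$D_P\ell_P^2=(1+O(\varepsilon))\,\ell\max(\ell,\ell_P)/\eta.\tag{5}$$

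**Coordinates.** The space has an orthonormal basis $e$, $n_s$ with $-c\le s\le M+c+T+1$. We set $n_s=0$ for $s<-c$. Step $k\ge2$ will move mainly along $n_{s(k)}$, where $s(F_t)=t$, and $s(k)=t-c$ for the other steps of cycle $t$. A coordinate $n_s$ is *unused* until the first step with $s(k)=s$.

Write $\hat g=g/(e^\top g)$ and $r_k=e^\top g_k$. The reference gradient in cycle $t$ is
$$b_t=e+\sum_{s<0,\ s\le t-c}A_sn_s+\psi\sum_{s<t-T}n_s.$$
Here $A_{-c}=0$, and the other $A_s=O_\eta(1/\ell)$ are fixed during the warm-up. Thus $|b_t|^2=1+O(\eta)$.

In cycle $t$, all vectors are supported on $e$ and on the $n_s$ with $s\le t+c+T+1$. We measure vector errors in the norm
$$\|z\|_t=|e^\top z|+\sum_s2^{t-s}\,\big|n_s^\top\big(z-(e^\top z)b_t\big)\big|.$$
We have $|z|=O(\|z\|_t)$, and the norms of cycles a bounded distance apart are uniformly equivalent. Also
$$b_t^\top z=|b_t|^2\,e^\top z+O_\eta(\|z\|_t/\ell).\tag{6}$$
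We drop the index $t$ when it is clear. Note that $O_\eta(1/\ell)$ is $O(1/W)$.

### 5.2 Invariants

The following statements hold in cycle $t$, just before $g_F$ is chosen. Put $u_t=\hat y_B$.

**(I1)** Each gradient so far is orthogonal to the steps of type $F$ or $O$ that were in memory at its iteration. All other pairs in memory that are older than $B$ are dead. Some $v_t\in\operatorname{span}(p_B,p_P)$ has $u_t^\top v_t=\hat g_P^\top v_t=-1$.

**(I2)** With the sum restricted to $s\ge0$,
$$v_t=-b_t/|b_t|^2-j\varepsilon\sum_{t-c<s<t}p_{F_s}+O(1/W).$$

**(I3)** For $k\ge2$, we have $p_k=\ell_k(n_{s(k)}+O(\eta))$ in the norm of its own cycle. Its entries on the coordinates still unused after step $k$ are $O(\varepsilon\ell_k)$.

**(I4)** For $s<t$,
$$y_{F_s}=-j\varepsilon b_s+O(1/\ell),\quad e^\top y_{F_s}=-j\varepsilon+O\Big(\frac1{\ell W}\Big),\quad y_{O_s}=O(1/\ell),\quad e^\top y_{O_s}=0.$$
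Both vectors have entries $O(\varepsilon/\ell)$ on the unused $n_i$ with $i<s+T$.

**(I5)** We have $u_t-\hat g_P=(1+O(\eta))\,\omega_t/\ell_P$, where $\omega_t=n_{t-c}+\rho_t+O(\eta)$. This last error has entries $O(\varepsilon)$ on unused coordinates. For $t<c$, $\rho_t=0$. For $t\ge c$, $\rho_t=-n_{t+T}-n_{t-T}+O(\eta)$, with the error supported on $s\le t-T$.

**(I6)** We have $u_t=b_t+\sigma_t/\ell+O(\eta/\ell)$, where
$$\sigma_t=\sum_{s=t-T}^{t-c-1}n_s-\sum_{s=t}^{\max(t,c)+T-1}n_s.$$

Thus a coordinate of the gradient is about $-1/\ell$ shortly before the run moves along it, and about $+1/\ell$ shortly afterwards. This is what will make the data convex.

At iterations $F_t$, $O_t$ and $R_{t+1}$, let $\mathcal U$ be the subspace of Lemma 2 for the current memory.

**Lemma 3 (Projections).** *Let $\Pi$ be the orthogonal projector onto $\mathcal U$, or onto $\mathcal U+\mathbb Rp_F$ once $p_F$ satisfies (I3). Let $\Pi^\perp=I-\Pi$.*

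1. *We have $\Pi z=O(\|z\|)$, with entries $O(\varepsilon\|z\|)$ on unused coordinates. For unused $n_s$, we have $\Pi n_s=O(\varepsilon)$.*
2. *If $b^\top z=O(\|z\|/W)$, then $e^\top\Pi^\perp z=O(\|z\|/W)$.*

*Proof.* In the spanning set, replace $v$ by $\bar v=v+j\varepsilon\sum p_{F_s}$, summed over the $s<t$ with $F_s$ in memory. By (S) and (I2), there are two cases:

- $\bar v=-b/|b|^2+O(1/W)$; or
- $F_{t+1-c}$ has been forgotten, and $\bar v/W=-n_{t+1-c}+O(\eta)$.

The other spanning vectors are of the form $p_k/\ell_k$. The main coordinates of all these vectors are distinct and lie in $(t+1-T,\,t]$. We obtain a bounded basis with Gram matrix $I+O(\eta)$ and with entries $O(\varepsilon)$ on unused coordinates. This proves part 1.

In the first case, $\Pi^\perp b=O(1/W)$. In the second case, $\Pi b=O(1/W)$, because
$$b^\top p_k=-1/r_k+(b-\hat g_k)^\top p_k=O_\eta(\ell_k/\ell).$$
Either way $b^\top\Pi^\perp z=O(\|z\|/W)$, and (6) gives part 2. ∎

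### 5.3 Construction of the Run

**Step 1: Initialization.** Let $\bar e=e-\ell^{-1}\sum_{s=0}^{c+T-1}n_s$. In the orthogonal basis $(\bar e,\,|\bar e|n_{-c})$, take
$$g_0=(\tfrac12,\tfrac32),\qquad g_1=(3,-1),\qquad g_2=(1,-1).$$
The steps stay in this plane. The relations $p_0\parallel g_0$, $y_{k-1}^\top p_k=0$ and $g_k^\top p_k=-1$ give
$$|\bar e|^2p_0=(-\tfrac15,-\tfrac35),\qquad|\bar e|^2p_1=(-\tfrac12,-\tfrac12),\qquad|\bar e|^2p_2=(0,1).$$
So $g_1\perp p_0$ and $g_2\perp p_1$. Pair $0$ dies because $E_1p_0\parallel p_2$. The invariants hold with $u_0=\bar e$ and $v_0=-\bar e/|\bar e|^2$.

Now assume the invariants in cycle $t$, and write $r=r_P$. The choices below raise $r_k$ by the increments and lower it by $j\varepsilon$ once per cycle. Hence $r_k=1+O(\eta)$ for $k\ge2$. Also $h\in[1/9,1]$. Since $m\ge5$, Lemma 2 applies up to iteration $R_{t+1}+1$. At each iteration, $\gamma$ denotes the current scaling.

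**Step 2: The fresh step.** With $\Pi$ projecting onto $\mathcal U$, set $g_F=r(u-\xi\Pi^\perp n_t)$. By (4),
$$p_F=\frac{hv+\gamma\xi Z_0n_t}{r\,(h+\gamma\xi^2|\Pi^\perp n_t|^2)}.$$
Let $\xi$ increase from $0$ to a large constant times $\eta/\max(\ell,\ell_P)$. In this range $|y_P|=O(1/\ell_P)$. By (5), $\gamma\xi$ therefore reaches $2\ell$, and we stop there.

By (I4)–(I6), we have $y_l^\top n_t=O(\varepsilon/\ell)$ for $l\in\mathcal A$, $\ y_P^\top n_t=O(\eta/\ell_P)$, and $u^\top n_t=-(1+O(\eta))/\ell$. So (3) gives $Z_0n_t=n_t+O(\eta)$, and
$$b^\top p_F=-1/r+(b-g_F/r)^\top p_F=-1+\frac{\gamma\xi}{h\ell}+O(\eta).$$
By continuity we can choose $\xi$ so that
$$b_t^\top p_{F_t}=0.\tag{7}$$
Then $p_F=\ell(n_t+O(\eta))$, with entries $O(\eta\varepsilon\ell)$ on the coordinates that remain unused.

**Step 3: The step along the old direction.** Define
$$q=-(u^\top p_F)\frac{\Pi^\perp p_F}{|\Pi^\perp p_F|^2},\qquad\alpha=-\frac{h\ell}{D_P\ell_P},\qquad g_O=\lambda(u+\alpha y_P+q),$$
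where $\lambda$ is fixed by $r_O=r-j\varepsilon$. Then $g_O\perp p_F$.

We have $u^\top p_F=-1+O(\eta)$. Lemma 3 and (7) give
$$q=\frac{n_t+O(\eta)}\ell,\qquad e^\top q=O\Big(\frac1{\ell W}\Big),\qquad e^\top y_P=O(\xi/W).$$
By (5), $\alpha y_P=O(\eta/\ell)$, and both $\alpha$ and $D_P\alpha^2$ are $O(\eta)$. This gives (I4) for $y_F$, and also
$$y_F^\top v=r-\lambda=j\varepsilon+O\Big(\frac1{\ell W}\Big).$$

By (3), $Z_0\Pi^\perp p_F=p_F+(u^\top p_F)v$. Therefore
$$E_FZ_0q=-|q|^2E_Fv.\tag{8}$$
Put $\tilde h=h+\gamma|q|^2$. Since $\gamma|q|^2=O(D_F/W^2)$, we have $\tilde h=h+O(\varepsilon)$. Now (4) gives
$$p_O=\frac{E_F(\tilde hv-\alpha D_Pp_P)}{\lambda(\tilde h+D_P\alpha^2)}=\ell\,(n_{t-c}+O(\eta)).\tag{9}$$

**Step 4: The retrieval.** Write $R=R_{t+1}$ and $n=n_{t+1-c}$. Recompute $q$ for the memory at iteration $R$. Its estimates and (8) still hold. Put
$$g^\circ=u+\alpha'y_P+q,\qquad\alpha'=-\frac{\tilde h}{\alpha D_P}=(1+O(\varepsilon))\frac{\ell_P}\ell.$$
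By (9), $g^\circ$ is orthogonal to $p_F$ and $p_O$. Moreover,
$$e^\top g^\circ=1+O\Big(\frac1{\ell W}\Big),\qquad\hat g^\circ=u+\frac{n_t+n_{t-c}+\rho_t+O(\eta)}\ell.\tag{10}$$

If cycle $t+1$ is a warm-up cycle, set $\nu=1$ and $a=n$. Otherwise set
$$\nu=W,\qquad a=-g^\circ+\frac{\rho_{t+1}}W,\qquad\rho_{t+1}=-n_{t+1+T}-\ell\,[\hat g^\circ-b_{t+2}]_{\le t+1-T}.$$
The bracket keeps only the coordinates $n_s$ with $s\le t+1-T$. By (I6) and (10), $\rho_{t+1}$ has the form required in (I5).

Let $\Pi$ now project onto $\mathcal U+\mathbb Rp_F$, and put
$$q'=\Pi^\perp a,\qquad\omega_{t+1}=\nu\big(q'-(e^\top q')\hat g^\circ\big).$$
In the warm-up case, Lemma 3 gives $\omega_{t+1}=n+O(\varepsilon)$ and $e^\top q'=O(1/W)$.

In the regular case we are in the second case of the proof of Lemma 3. The inner product of $a$ with $\bar v/W$ is $(1+O(\eta))/W$. Its inner products with the other basis vectors are $O(\eta/W)$. So $\Pi a=-(n+O(\eta))/W$, and $\omega_{t+1}$ is as in (I5). Since $a=-b+O(1/W)$ and $a^\top\Pi a=|\Pi a|^2$, relation (6) gives $e^\top\Pi a=O(W^{-2})$. Hence, in the regular case,
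$$e^\top q'=-1+O(W^{-2}),\qquad|q'|^2=|b|^2+O(W^{-2}),\qquad a^\top g^\circ=-|b|^2+O(W^{-2}).\tag{11}$$

In both cases, set $g_R=\lambda'(g^\circ-\tau q')$. Here $\lambda'$ is fixed by $r_R=r_O$, and $0\le\tau\le\eta\nu/\max(\ell,\ell_R)$. Then $y_O$ satisfies (I4). Define
$$w=E_OE_Fv,\qquad\chi=E_OE_FZ_0q',\qquad h'=\gamma|q|^2+h+D_P\alpha'^2.$$
By (9), $E_OE_F$ maps $\operatorname{span}(v,p_P)$ onto the line through $w$. So $z_B$ and $z_P$ are multiples of $w$. Equations (4) and (8) give $H_Rg^\circ=-h'w$ and $H_Rq'=\gamma\chi$. Since $q\perp q'$, we also have
$$w^\top g^\circ=-1,\qquad\chi^\top g^\circ=0,\qquad w^\top q'=0,\qquad\chi^\top q'=|q'|^2.\tag{12}$$
Therefore
$$p_R=\frac{w+\iota\chi}{\lambda'(1+\iota\tau|q'|^2)},\qquad\iota=\frac{\gamma\tau}{h'}.\tag{13}$$

We choose $\tau$ so that $\iota=\ell_R/\nu$. This is where the standard scaling is essential. It gives
$$\frac{h'}\gamma=O\Big(\frac1{\ell^2}+\frac{1+D_P\alpha'^2}{D_O\ell^2}\Big).$$
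This is $O(\eta^{-2}\varepsilon^{-4}\ell^{-2})$ in the regular case and $O(\eta^{-1}\ell^{-2})$ in the warm-up case. In both cases, at the largest allowed $\tau$ the value of $\iota$ exceeds $\ell_R/\nu$ by a factor of order at least $1/\eta$. The required $\tau$ exists by continuity, and it satisfies $\iota\tau\le\eta$.

It remains to locate $w$ and $\chi$. From $y_O^\top E_Fv=\lambda-\lambda'$ we get
$$w=v-j\varepsilon p_F+O(\tau|e^\top q'|)\,p_O+O(1/W).\tag{14}$$
Let $Q=I-\sum p_ly_l^\top$, summed over all pairs of type $F$ or $O$ in memory. The vector $\chi-a$ lies in the span of $w$ and these $p_l$. Both $\chi$ and $w$ are orthogonal to these $y_l$. Together with (12), this gives
$$\chi=Qa+(a^\top g^\circ)\,w.\tag{15}$$

In the warm-up case it follows that $\chi=n+O(\eta)$. In the regular case, (I4) gives $y_l^\top a=-|b|^2e^\top y_l+O(1/(\ell W))$. Using (S), and then (11), (14) and (I2), we obtain
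$$Qa=-b-j\varepsilon|b|^2\sum_{t+1-c<s\le t}p_{F_s}+O(1/W),\tag{16}$$
$$\chi=j\varepsilon|b|^2\,p_{F_{t+1-c}}+O(\tau)\,p_O+O(1/W).\tag{17}$$
So $\chi$ points along the forgotten step. In both cases, (13) gives (I3) for $p_R$.

**Step 5: The passes.** Take $g_{R+1}$ proportional to $g^\circ+q'/(\iota|q'|^2)$. By (12) and (13), it is orthogonal to $p_R$. For each further pass $k+1$, take $g_{k+1}$ proportional to $y_{k-1}$. Fix the scales by $r_{k+1}=r_k+\varepsilon_k$.

By (S), $\mathcal U$ and $Z_0$ are the same at iterations $R$ and $R+1$. So (4) shows that $p_{R+1}$ lies on the line $E_R\operatorname{span}(w,\chi)=\mathbb R\,E_Rw$. Hence the pairs $B$ and $P$ of cycle $t$ die. At a further pass, (2) gives $p_{k+1}\parallel z_{k-1}$, so pair $k-1$ dies.

All travel steps of cycle $t+1$ therefore lie in $\operatorname{span}(w,\chi)$, and their gradients lie in $\operatorname{span}(g^\circ,q')$. Define
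$$v_{t+1}=(e^\top g^\circ)\,w-\frac{e^\top q'}{|q'|^2}\,\chi.$$
By (12), $g^\top v_{t+1}=-e^\top g$ for every $g\in\operatorname{span}(g^\circ,q')$. The conditions $g_k^\top p_{k+1}=g_{k+1}^\top p_{k+1}=-1$ then give
$$r_{k+1}\,p_{k+1}=v_{t+1}+\varepsilon_kp_k.\tag{18}$$

We now check the invariants for cycle $t+1$. Statements (I1) and (I4) hold by construction.

- **(I2).** In the warm-up case use (14). In the regular case, (11) and (15) give $v_{t+1}=Qa/|b|^2+O(1/W)$, and (16) applies.
- **(I3).** This follows from (18).
- **(I5).** We have $\hat g_{R+1}-\hat g_R=(1+O(\eta))\,\omega_{t+1}/\ell_R$ and $\hat y_k-\hat g_{k+1}=(r_k/\varepsilon_k)(\hat g_{k+1}-\hat g_k)$.
- **(I6).** The difference $u_{t+1}-\hat g^\circ$ is $\omega_{t+1}$ times a scalar $(1+O(\eta))/\ell_P$. In the warm-up case we call this scalar $A_{t+1-c}$. In the regular case it is $O(\eta/\ell)$. Now apply (10).

**The constants do not grow with $t$.** In (I6), the vector $\rho_t$ removes the accumulated error on all coordinates $s\le t-T$. So the error is a sum over boundedly many cycles. Statement (I2) is rederived in each regular cycle using only boundedness of the earlier quantities.

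The estimate of $p_F$ in Step 2 uses only such boundedness, the scalars $r_k$, $|b|$ and $\iota\tau$, and the entries on unused coordinates. Those entries have the stated bounds as soon as the unused entries of the earlier $p_{F_s}$ are at most $\varepsilon\ell$. Step 2 returns the better bound $O(\eta\varepsilon\ell)$. Every other estimate follows from those on the $p_{F_s}$ by a chain of bounded length. This closes the induction.

### 5.4 Interpolation Conditions

Set $x_{k+1}=x_k+D_kp_k$ and $f_{k+1}=f_k-D_k/2$. For $i,k\le N$, let $\mathcal I$ be the set of steps between $x_i$ and $x_k$, and put $D(\mathcal I)=\sum_{l\in\mathcal I}D_l$. Then
$$\Delta(i,k)=\begin{cases}\sum_{l\in\mathcal I}D_l\,(-g_k^\top p_l-\tfrac12)&\text{if }i>k\ \text{(forward)},\\[2pt]\sum_{l\in\mathcal I}D_l\,(g_k^\top p_l+\tfrac12)&\text{if }i<k\ \text{(backward)}.\end{cases}$$

**A long-range estimate.** For a step $l>F_{c-1}$ in cycle $t$,
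$$b_t^\top p_l=0\ \text{ if }l=F_t,\qquad b_t^\top p_l=-1+O(\eta)\ \text{ otherwise},\tag{19}$$
up to an additional error $O(\eta\Gamma)$ when $t<2c$.

For retrievals, this follows from (13), (17) and (7). Here we use $\iota/W=O(\varepsilon)$, and $(b_t-b_{t-c})^\top p_{F_{t-c}}=O(\eta\psi\ell)$ for $t\ge2c$. For $t<2c$ the last quantity is $O(\eta)$. For the other steps, (19) then follows from (18) and (9). In particular,
$$e^\top p_l=O(1)+O_\eta(2^{-t}\Gamma).\tag{20}$$

By (I3), $p_l-(e^\top p_l)b_t$ equals $\ell_ln_{s(l)}$ plus an error. The $n_s$-entry of this error is $O(\eta\ell_l2^{s-t})$, and it vanishes for $s>t+c+T+1$. Summed over all steps, each coordinate therefore receives $O(\Gamma\ell)$ from the main terms and $O(\eta\Gamma\ell)$ from the errors.

Let $k>F_{c-1}$ lie in cycle $t$. Then $\hat g_k=b_t+\sigma/\ell+O(\eta/\ell)$, where $\sigma=\sigma_t$, except that $\sigma=\sigma_t+n_t$ when $k=O_t$. For a step $l$ in cycle $t'$, split
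$$\hat g_k=b_{t'}+(b_t-b_{t'})+(\hat g_k-b_t).$$
Use (19), (20), the coordinate sums above and $\psi^2M\le\eta$. For any interval $\mathcal I$ of steps after $F_{c-1}$, we obtain
$$\sum_{l\in\mathcal I}\hat g_k^\top p_l=-|\mathcal I'|+\psi\!\!\sum_{l\in\mathcal I,\ s(l)<t-T}\!\!\ell_l+\frac1\ell\sum_{l\in\mathcal I}\ell_l\,\sigma^\top n_{s(l)}+O(\eta|\mathcal I|+\eta\Gamma).\tag{21}$$
Here $\mathcal I'$ is the set of steps in $\mathcal I$ that are not of type $F$, so $|\mathcal I'|\ge\frac34|\mathcal I|-1$. For $3\le k\le F_{c-1}$, and also for $\bar e$ in place of $\hat g_k$, the same splitting gives
$$\sum_{l\in\mathcal I}\hat g_k^\top p_l=-|\mathcal I'|+O(\eta|\mathcal I|)+O_\eta(\Gamma).\tag{22}$$

**Lemma 4 (Norms).** *Let $\Theta=\varepsilon^2\Gamma^2\ell^2$, and let $D_0$ be a constant multiple of $\Theta$. Then*
$$D(\mathcal I)=O_\eta(\Theta),\qquad|g_i-g_k|^2=O_\eta(D(\mathcal I)),\qquad|x_i-x_k|^2=O_\eta(\Theta\,D(\mathcal I)).$$

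*Proof.* Each of the boundedly many steps $l\le F_{c-1}$ has $|y_l|^2=O_\eta(D_l)$ and $D_l(1+|p_l|^2)=O_\eta(\Theta)$. So we may assume that $\mathcal I$ lies after $F_{c-1}$.

There $D(\mathcal I)=\varepsilon^2|\mathcal I|$ with $|\mathcal I|=O(\Gamma^2\ell^2)$. The numbers $r_k$ vary by $O(\varepsilon)$, because the increments of a regular cycle sum to $j\varepsilon$. Hence $|g_i-g_k|^2=O(\varepsilon^2+\psi^2|\mathcal I|)$. By (20) and the geometric decay of the entries,
$$\Big|\sum_{l\in\mathcal I}p_l\Big|^2=O_\eta\big(|\mathcal I|\,\Gamma^2\ell^2+|\mathcal I|^2\big)=O_\eta\big(|\mathcal I|\,\Gamma^2\ell^2\big).\qquad∎$$

**Lemma 5 (Convexity).** *If $D_0/\Theta$ is a large enough constant, then $\Delta(i,k)\ge D(\mathcal I)/8$ for all $i,k\le N$.*

*Proof.* Call a step $l\ge k$ *good* if $g_k^\top p_l=-1+O(\eta)$. Call a step $l<k$ good if $g_k^\top p_l\ge-O(\eta)$. A good step contributes at least $D_l/4$ to $\Delta(i,k)$. Steps $k$ and $k-1$ are always good.

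If $k\ge3$ is within a bounded number of cycles of cycle $t$, then $g_k^\top v_t=-1+O(\eta)$ by (I2). By (18), goodness then propagates away from $k$ along the travel steps of cycle $t$. We also use
$$\hat g_k^\top p_l=-1/r_l+(\hat g_k-\hat g_l)^\top p_l=(\hat g_k-\hat g_{l+1})^\top p_l.\tag{23}$$

*Case 1: forward, with $k>F_{c-1}$.* Let $F_s$ be the first fresh step with $F_s\ge k$. In (21), the sum with $\psi$ is empty and every term $\sigma^\top n_{s(l)}$ is nonpositive. If $R_{s+c}\in\mathcal I$, that step contributes $-\Gamma$. The right side of (21) is then at most $-(\frac34-O(\eta))|\mathcal I|$, which suffices.

Otherwise $|\mathcal I|$ is bounded, and we claim that all its steps are good. For steps of type $F$ or $O$ this follows from (23), since $\hat g_k$ and $\hat g_l$ agree on $n_{s(l)}$ up to $O(\eta/\ell)$.

By propagation, it remains to treat a retrieval $R_{t+1}>k$. It has $F_{t+1-c}<k$. If $F_{t+1-c}$ is in memory at iteration $k$, then $g_k^\top p_{F_{t+1-c}}=0$. If not, then $k$ lies in cycle $t$ by (S), and $g_k^\top v_t=-r_k+O(1/W)$. Since $g_k$ is orthogonal to the other fresh steps in (I2), we get
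$$j\varepsilon\,g_k^\top p_{F_{t+1-c}}=O(1/W).$$
In both situations (17) gives $\iota\,g_k^\top\chi=O(\eta)$. By (13) and (14), the retrieval is good.

*Case 2: backward, with $i>F_{c-1}$.* Now every term $\sigma^\top n_{s(l)}$ in (21) is nonnegative. The sum with $\psi$ is at least $|\mathcal I|-O(1)$, because $\psi\Gamma\ell=6$ and a cycle has at most six steps. Suppose that $\mathcal I$ contains a complete cycle. The retrieval of the last complete cycle then contributes $+\Gamma$. So the right side of (21) is at least $-O(\eta|\mathcal I|)$, which suffices.

Otherwise all steps of $\mathcal I$ are good. For steps of type $F$ or $O$, use (23). For the last pass $P$ of a cycle $s$, the number $g_k^\top p_P$ equals

- $0$ if $k=F_s$;
- $\lambda\alpha=O(\eta)$ if $k=O_s$;
- $(1+O(\eta))\,\ell_P/\ell$ if $k>O_s$, by (23).

Propagation covers the other travel steps.

*Case 3: $3\le\min(i,k)\le F_{c-1}$.* Suppose first that $\mathcal I$ contains no fresh step. It then consists of some of the steps $O_{t-1},R_t,\dots,F_t-1$. The pair $O_{t-1}$ is inert up to iteration $F_t$, since $j_t+2\le m$. By Lemma 1 and propagation, all these steps are good.

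Now suppose that $\mathcal I$ contains a fresh step. Every step $3\le l\le F_{c-1}$ has $g_k^\top p_l=O_\eta(1)$, and those not of type $F$ have $D_l=O_\eta(1)$.

In the backward direction, every $F_t\in\mathcal I$ with $t<c$ is good by (23). The terms $A_s$ introduced after $F_t$ do no harm, because they meet only entries $O(\varepsilon\ell)$ of $p_{F_t}$. These fresh steps dominate the other early steps. Case 2 covers the steps after $F_{c-1}$.

In the forward direction, let $F_t$ be the first fresh step in $\mathcal I$. It is good, because $g_P^\top p_F=-1$, $u^\top p_F=-1+O(\eta)$, and the pair $O_{t-1}$ is inert. Here we use that the normalized gradients of the travel steps equal $\hat g_P+O(\eta)(u-\hat g_P)$. By (22), the steps after $F_{c-1}$ contribute at least $\varepsilon^2/8$ each, up to a total loss $O_\eta(\varepsilon^2\Gamma)$. The number $D_{F_t}\ge\varepsilon^{-j-1}$ dominates this loss, the later $D_{F_s}$ with $s<c$, and the other early steps.

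*Case 4: $\min(i,k)\in\{1,2\}$.* If $i,k\le3$, the claim follows from Step 1 and $D_2\gg D_1$. For $k\ge3$ we have $g_k^\top p_2=O(1/\ell)$ and $g_k^\top p_1=O(1)$. So $D_2=\ell^2/\eta$ and the previous cases settle the backward direction.

For $k\in\{1,2\}$ we have $g_k=r_k\bar e-|\bar e|n_{-c}$ with $r_k\ge1$, and step $2$ is good. Apply (22) to $\bar e$, and note that
$$n_{-c}^\top(x_i-x_3)=O_\eta(\varepsilon^{-j-2}\ell).$$
All losses are again dominated by $D_2$.

*Case 5: $\min(i,k)=0$.* For $k\ge1$ we have $g_k^\top p_0\ge-\frac15-O(\eta)$, which settles the backward direction. In the forward direction, Lemma 4 applied to the steps $l\ge1$ gives $\Delta(i,0)\ge D_0/2-O_\eta(\Theta)$. The implied constant does not depend on $D_0$, so a large $D_0/\Theta$ suffices. ∎

### 5.5 End of the Proof

Let $G=f_0-f_N$, which is of order $\Theta$. Add the triple
$$x_\star=x_N-4Ge,\qquad g_\star=0,\qquad f_\star=f_N-G.$$
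Since $r_k\ge\frac12$ for all $k$, we have $\Delta(\star,k)=\Delta(N,k)+(4r_k-1)G\ge G$. Also $\Delta(k,\star)\ge G$, $\ |g_k|=O(1)$ and $|x_k-x_\star|=O_\eta(\Theta)$.

Together with Lemmas 4 and 5, this shows that (1) holds with $L=C$ and $\mu=1/(C\Theta)$, where $C$ depends only on $m$ and $\eta$. Let $f\in\mathcal F_{\mu,L}$ interpolate the data.

Each $s_k$ is a positive multiple of $-H_kg_k$, and $g_{k+1}^\top s_k=0$. By strict convexity, $x_0,\dots,x_N$ is therefore the run of $(\mathcal M)$ on $f$ with exact line search. Since $f_k-f_{k+1}=-\frac12g_k^\top s_k$, the strong Wolfe conditions hold. Moreover,
$$f_N-f_\star=\tfrac12(f_0-f_\star).$$

The condition number is $\kappa=C^2\Theta=C^2\eta^{-8}\varepsilon^{-4j-12}$. Every large value is attained by some $\varepsilon$. The number of iterations $N$ is of order $\Theta/\varepsilon^2$, that is, of order $\kappa^{1+1/(2j+6)}$. Finally, multiplying $f$ by a positive constant does not change the iterates, so any value of $L$ can be obtained. ∎

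## 6 Extensions

On $L$-smooth convex functions, the gradient method satisfies $f(x_N)-f_\star=O(L|x_0-x_\star|^2/N)$. This guarantee also fails for L-BFGS.

**Corollary 1 (Smooth convex functions).** *Let $m\ge5$. For every large $N$ there are an $L$-smooth convex function and a starting point for which $(\mathcal M)$, with the standard scaling and exact line search, satisfies*
$$f(x_N)-f_\star\ge\frac{L\,|x_0-x_\star|^2}{C_m'\,N^{1/(1+\delta)}},$$
*where $C'_m$ depends only on $m$. The exponent $1/(1+\delta)$ is $8/9$, $10/11$ or $12/13$.*

*Proof.* Apply Theorem 1 with $\kappa=(C_mN)^{1/(1+\delta)}$, and use $f(x_0)-f_\star\ge\frac L{2\kappa}|x_0-x_\star|^2$. ∎

## 7 Conclusion

For every memory size $m\ge5$, standard L-BFGS is polynomially slower than the gradient method in the worst case, on both strongly convex and convex functions. Making the scaling monotone removes this effect and yields an explicit Lyapunov function.

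Several questions remain open. We do not claim that the exponents are sharp, and the construction does not cover $m\le4$. Its dimension is proportional to the number of iterations, and it needs very large $\kappa$. It rules out any $O(\kappa)$ guarantee based on exact line search or on the Wolfe conditions alone, but it does not analyze a particular inexact line search routine.

## Appendix A. Proof of Theorem 2

We use the classical identities
$$\Phi_l(H)^{-1}=H^{-1}-\frac{H^{-1}s_ls_l^\top H^{-1}}{s_l^\top H^{-1}s_l}+\frac{y_ly_l^\top}{D_l},\qquad\frac{\det\Phi_l(H)}{\det H}=\frac{s_l^\top H^{-1}s_l}{D_l}.$$
Convexity and smoothness give $|y_l|^2\le LD_l$. Hence $1/L\le\gamma_k\le1/\mu$ and $H_k^{-1}\preceq(m+1)LI$.

**Forgetting a pair.** Suppose that $\gamma|y_l|^2\le D_l$, and let $o=y_l/|y_l|$. The first identity gives $\Phi_l(\gamma I)\succeq\gamma(I-\frac12oo^\top)$.

The later updates compose to a map $H\mapsto ZHZ^\top+Y$ with $Y\succeq0$. Put $X=\gamma ZZ^\top+Y$ and $z=\sqrt\gamma\,Zo$. Then $zz^\top\preceq X$, so
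$$\det\big(X-\tfrac12zz^\top\big)\ge\tfrac12\det X.$$
Thus dropping the oldest pair multiplies the determinant by at most $2$. Dropping all pairs in turn shows that $U_k\ge1$. Also $U_0^\theta\le\kappa^{1/\kappa}\le2$.

**Decrease.** We pass from $H_k$ to $H_{k+1}$ in three operations.

1. Append pair $k$. By the Wolfe conditions, this multiplies the determinant by
$$\frac{(g_k^\top s_k)^2}{D_k\,g_k^\top H_kg_k}\le\frac{(m+1)L\,\big(f(x_k)-f(x_{k+1})\big)}{c_1(1-c_2)\,|g_k|^2}.$$
2. Lower $\gamma_k$ to $\gamma_{k+1}$. The quantity $\det(ZZ^\top+Y/\gamma)$ is a polynomial in $1/\gamma$ with nonnegative coefficients and degree at most $\operatorname{rank}Y\le m+1$. So $\gamma^{m+1}\det(H/\gamma)$ does not increase.
3. If $k\ge m$, drop the oldest pair, at the cost of a factor $2$. If $k<m$, the factor $2^{\min(k,m)}$ doubles instead.

Put $\varrho=U_{k+1}/U_k$. Since $|g_k|^2\ge2\mu(f(x_k)-f_\star)$, these bounds give
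$$f(x_k)-f(x_{k+1})\ge\theta\varrho\,(f(x_k)-f_\star).$$
Therefore
$$\frac{\mathcal V_{k+1}}{\mathcal V_k}\le(1-\theta\varrho)\,\varrho^\theta\le\exp\big(-\theta\varrho+\theta(\varrho-1)\big)=\exp(-\theta).\qquad∎$$
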